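\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\opt}{\mathsf{Opt}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supply}{supply}
\DeclareMathOperator{\demand}{demand}

\title{Directed Steiner Tree in Planar Digraphs\\ Admits a Constant-Factor Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial-time $O(1)$-approximation for directed Steiner tree in planar digraphs with arbitrary non-negative costs. The best previous ratio was $O(\log k)$ for $k$ terminals, due to Friggstad and Mousavi. We also obtain constant ratios for prize-collecting Steiner tree and $k$-MST in planar digraphs.

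The main idea is to cut the graph along paths of the optimal solution, although these paths have no short description. A dynamic program generates the two sides of each path independently. A linear program makes the two sides agree on average, and correlated rounding repairs their disagreement. The rounding loses a factor of $2$ in total, however deeply the cuts are nested.
\end{abstract}

\section{Introduction}

Connectivity problems in \emph{undirected} planar graphs are now well understood. Steiner tree has a polynomial-time approximation scheme (PTAS)~\cite{BKM09}. Recently Le~\cite{Le26} found a common route to many such schemes: every planar metric embeds into random graphs of treewidth $O(\log n/\epsilon)$ with expected distortion $1+\epsilon$. Steiner tree, its prize-collecting version and $k$-MST are among the applications.

No such embedding exists for digraphs. Orient a $\sqrt n\times\sqrt n$ grid rightwards and upwards. A host digraph with finite distortion preserves reachability. If the host paths for two grid arcs meet, then both tails reach both heads, so the arcs are close in the grid. Each host vertex therefore lies on $O(1)$ of these paths, and the host has treewidth $\Omega(\sqrt n)$.

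Much less is known about the directed problems. The basic one is \emph{directed Steiner tree} (DST): given a digraph with non-negative arc costs $c$, a root $r$ and $k$ terminals, find a cheapest out-tree rooted at $r$, or \emph{$r$-tree}, containing the terminals. In general digraphs DST has an $O(k^\epsilon)$-approximation~\cite{CCC99} and is hard to approximate within $\log^{2-\epsilon}k$~\cite{HK03}.

For planar digraphs, Demaine, Hajiaghayi and Klein~\cite{DHK14} showed that a non-crossing fractional flow can be rounded with constant loss, but it is not known how to find a cheap flow of this kind. Friggstad and Mousavi obtained a constant ratio when no two Steiner vertices are adjacent~\cite{FM23a}, and ratio $O(\log k)$ for all planar instances~\cite{FM23b}. The latter algorithm led to polylogarithmic ratios for group, polymatroid, forest and length-constrained problems~\cite{CJKZZ24,CJ25,CJ26}. For DST itself, $O(\log k)$ has remained the best polynomial-time ratio; see~\cite{CJ26}.

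\begin{question}\label{q:main}
Can directed Steiner tree in planar digraphs be approximated within a constant factor in polynomial time?
\end{question}

\subsection{Our Results}

We answer Question~\ref{q:main} affirmatively.

\begin{theorem}\label{thm:main}
Directed Steiner tree in planar digraphs has a deterministic polynomial-time $O(1)$-approximation.
\end{theorem}

Vertex costs are also allowed, since the cost of a vertex can be added to each arc entering it. Theorem~\ref{thm:main} follows from a prize-collecting guarantee that loses nothing on the penalties.

\begin{theorem}\label{thm:pc}
There are an absolute constant $C\ge1$ and a deterministic polynomial-time algorithm that, given a planar digraph on $V$ with root $r$, arc costs $c\ge0$ and vertex penalties $\pi\ge0$, returns an $r$-tree $T$ such that every $r$-tree $T^*$ satisfies
\[
 c(T)/C+\pi(V\setminus V(T))\le c(T^*)+\pi(V\setminus V(T^*)).
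\]
\end{theorem}

In \emph{directed $k$-MST}, we seek a cheapest $r$-tree containing at least $k$ vertices of a given terminal set.

\begin{theorem}\label{thm:kmst}
Directed $k$-MST in planar digraphs has a deterministic polynomial-time $O(1)$-approximation.
\end{theorem}

Thus all three tree problems in~\cite{Le26} have constant ratios in planar digraphs. The constants and the degree of the running time are large, and we have not optimized them. We do not obtain a PTAS, or a bound on the integrality gap of the cut relaxation.

\subsection{Key Technical Ideas}

\paragraph{Previous recursion.}
The algorithm of~\cite{FM23b} buys a separator made of three shortest paths~\cite{LT79,Tho04} and recurses. A separator may cost as much as the optimal tree $T^*$ without making the rest of $T^*$ any cheaper. So each of the $\log k$ levels is charged the full optimum.

We would prefer to cut along a long path of $T^*$. That path would then be paid for, and would never be charged again. However, it may wind between many terminals. A dynamic program cannot remember it, and so cannot force the subproblems on its two sides to use the same path.

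\paragraph{Patches and holes.}
We drop this requirement. Close the unknown path into a cycle with a shortest path between its ends. The subproblem outside the cycle chooses its own version of the path, and leaves the enclosed region as a \emph{hole}. The subproblem inside chooses another version, and solves the region that this version encloses. We call such a partial solution a \emph{patch}; it may have holes of its own.

A patch sees only one side of each unknown path. It can therefore generate the path arc by arc and forget each arc at once, much as in the algorithm for terminals on one face~\cite{EMV87}. The enclosed region is a linear function of the arcs, by the winding-number weights of Park and Phillips~\cite{PP93}. Hence we can optimize over patches when the faces carry prices.

\paragraph{Agreement on average.}
As in~\cite{Le26}, an oracle for all prices yields a distribution by duality. Ours is a fractional family of patches that covers each face at least as often as the corresponding holes do. (Chan, He and Xue~\cite{CHX24} used winding-number constraints in an LP for enclosing points.)

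To fill a hole, we lay patches on it one after another, and each takes the part that is still uncovered. This is the rounding scheme of Kleinberg and Tardos~\cite{KT02}. We buy only the visible arcs of each patch. Patch boundaries are made of directed paths, so a path that emerges from under an earlier patch starts at a vertex that is already reached. Each patch is visible at a given face with probability at most its LP value, at every depth of the recursion. Thus no loss accumulates. We present a derandomized form of this procedure.

\section{Preliminaries}

We work with \emph{unit instances}; general costs are treated in Section~\ref{sec:finish}. Here $G=(V,A)$ is an orientation of a simple planar graph with $N\ge4$ vertices, all reachable from $r$, and every arc has length $1$. We write $d$ for directed distance and $|H|$ for the number of arcs of $H$. Break ties by giving the $i$th arc length $1+2^{-i}$, and call the resulting unique shortest paths \emph{canonical}. Subpaths of canonical paths, including single vertices, are canonical.

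Extend the underlying graph to a simple triangulation $\Delta$ of the sphere. The added edges cannot be bought. Let $\cF$ be the set of triangles of $\Delta$. For each vertex $t$, fix a triangle $f(t)$ incident with it. A \emph{region} is a subset of $\cF$.

\paragraph{Winding functions.}
Fix a spanning tree of the dual of $\Delta$, rooted at a triangle $f_0$. For an oriented edge $e$, define $w(e):\cF\to\{-1,0,1\}$ as follows. Its value at $f$ is $1$ if the tree path from $f_0$ to $f$ crosses $e$ from right to left, $-1$ if it crosses from left to right, and $0$ otherwise. Extend $w$ additively to walks and sets of oriented edges. If $\partial U$ is the boundary of a region $U$, oriented with $U$ on its left, then counting entries and exits gives
\begin{equation}\label{eq:green}
 w(\partial U)=\one_U-\one_U(f_0).
\end{equation}

\paragraph{Detours.}
The paths that our dynamic program generates must be simple. We ensure this by drawing them from auxiliary acyclic graphs. A \emph{label} $\lambda$ consists of:
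\begin{itemize}
\item a canonical path $P_\lambda$, ending at a vertex $v$;
\item a subpath $B_\lambda$ of $P_\lambda$ from $y$ to $y'\ne y$, called the \emph{base};
\item integers $0\le h^-\le h^+\le N$;
\item a \emph{side} $s\in\{+1,-1\}$, meaning left or right, and a \emph{depth} in $\{1,\dots,2N\}$.
\end{itemize}
Let $V_\lambda$ consist of $y$, $y'$, and the vertices $a\notin P_\lambda$ with $h^-\le d(a,v)\le h^+$. Give $y$ rank $+\infty$, give $y'$ rank $-\infty$, and give every other $a\in V_\lambda$ rank $d(a,v)$.

For $a,b\in V_\lambda$ with $a$ of larger rank, consider the directed $a$--$b$ paths that use no arc of $P_\lambda$ and whose inner vertices lie in $V_\lambda$, with ranks strictly between those of $a$ and $b$. If there is such a path, fix a shortest one and call it the \emph{hop} from $a$ to $b$. The acyclic digraph $\cD_\lambda$ is obtained from $V_\lambda$ by adding a copy of each hop, with new inner nodes.

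A \emph{$\lambda$-detour} is the image $E$ in $G$ of a $y$--$y'$ path of $\cD_\lambda$. The interiors of its hops occupy disjoint ranges of ranks, so $E$ is a simple path and $E\cup B_\lambda$ is a simple cycle of $\Delta$. Let $\Gamma_\lambda(E)$ be the region bounded by this cycle that lies on side $s$ of $E$. The triangle $f_\lambda$ on side $s$ of the first arc of $B_\lambda$ is never in this region. Put $u_\lambda(e)=s\,(w(e)-w(e)(f_\lambda))$ and extend additively. By~\eqref{eq:green}, every $\lambda$-detour satisfies
\begin{equation}\label{eq:region}
 \one_{\Gamma_\lambda(E)}=u_\lambda(E)-u_\lambda(B_\lambda).
\end{equation}
We also use a \emph{root label} $\rho$ of depth $0$, where $P_\rho$ is the single vertex $r$. There are polynomially many labels.

\section{The Algorithm}

\subsection{Patches}

Let $M$ be a sufficiently large absolute constant. A \emph{wire} is a tuple $(\lambda,a,b,\sigma)$, where $a,b$ are nodes of $\cD_\lambda$ and $\sigma=\pm1$. It stands for an $a$--$b$ path of $\cD_\lambda$ that has not yet been chosen. A \emph{state} is a triple $(L,O,g)$, where:
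\begin{itemize}
\item $L$ is a set of at most $M$ canonical paths;
\item $O$ is a multiset of at most $M$ wires;
\item $g:\cF\to\mathbb Z$ is the sum of an integer constant in $[-MN,MN]$ and at most $M$ terms $\pm w(P)$, each $P$ being a canonical path or an oriented edge of $\Delta$.
\end{itemize}
There are polynomially many states. The \emph{sources} of a state are $r$, the vertices on the paths of $L$, and the images in $G$ of the ends of its wires. Informally, the sources are known to be reachable. The region still to be solved is $g$ plus a term $\sigma u_\lambda(\text{path})$ for each wire.

The following rules replace a state by one, two or no states. In addition, any rule may discard paths from $L$.
\begin{description}
\item[Buy.] Add to $L$ a canonical path that starts at a source.
\item[Open.] For a label $\lambda\ne\rho$ with $P_\lambda\in L$, add the wire $(\lambda,y,y',-1)$ and add $u_\lambda(B_\lambda)$ to $g$.
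\item[Cut.] Replace a wire $(\lambda,a,b,\sigma)$ by two wires $(\lambda,a,a',\sigma)$ and $(\lambda,a',b,\sigma)$.
\item[Fix.] Remove a wire $(\lambda,a,b,\sigma)$ for which $ab$ is an arc of $\cD_\lambda$. Add $\sigma u_\lambda(e)$ to $g$, where $e$ is the image of this arc.
\item[Split.] Pass to two states $(L,O_1,g_1)$ and $(L,O_2,g_2)$ with $O=O_1\uplus O_2$ and $g=g_1+g_2$.
\item[Leaf.] If $O=\varnothing$ and $g=\one_{\{f\}}$ for a triangle $f$, stop. The \emph{penalty} of this leaf is the sum of $\pi(t)$ over the vertices $t$ with $f(t)=f$ that are not sources.
\end{description}
The \emph{start state} of $\rho$ is $(\{P_\rho\},\varnothing,\one_\cF)$. The start state of $\lambda\neq\rho$ is
\[
 \big(\{P_\lambda\},\ \{(\lambda,y,y',+1)\},\ -u_\lambda(B_\lambda)\big).
\]

\begin{definition}[Patch]
A \emph{patch} $X$ with label $\lambda(X)$ is a tree of at most $MN$ rule applications that begins at the start state of $\lambda(X)$ and has a Leaf at the end of every branch. Every opened label must have depth one more than $\lambda(X)$.
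\end{definition}

The Cut and Fix steps of a patch resolve each wire into a path. In particular, the wire of the start state becomes a detour $E_X$. We put $\Gamma(X)=\Gamma_{\lambda(X)}(E_X)$, or $\Gamma(X)=\cF$ if $\lambda(X)=\rho$. An Open step with label $\lambda$ likewise yields a detour $E$, and we call $(\lambda,\Gamma_\lambda(E))$ a \emph{hole} of $X$.

Let $S(X)$ be the union of the bought paths and all these detours. Let $V(X)$ consist of $r$ and the vertices of $S(X)$ and $P_{\lambda(X)}$. Let $\len(X)$ be the total length of the bought paths plus the number of Fix steps, so $|S(X)|\le\len(X)$. Let $\pen(X)$ be the total penalty of the leaves.

\begin{lemma}\label{lm:patch}
For every patch $X$:
\begin{enumerate}
\item The regions of its holes and the triangles of its leaves partition $\Gamma(X)$.
\item $V(X)$ contains all sources of all its states, and each vertex of $V(X)$ is reachable in $S(X)$ from $r$ or from a vertex of $P_{\lambda(X)}$.
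\end{enumerate}
\end{lemma}
\begin{proof}
Associate with each state the function $g+\sum\sigma u_\lambda(R)$, summed over its wires, where $R$ is the path into which the wire is resolved. By~\eqref{eq:region}, this function is $\one_{\Gamma(X)}$ at the start, and Open subtracts the indicator of the new hole. Buy, Cut and Fix preserve it, and it is additive under Split. Hence $\one_{\Gamma(X)}$ is the sum of the indicators of the holes and leaves, which proves item~1.

Item~2 follows by induction from the start state. Every new source lies on a bought path or detour that is contained in $S(X)$ and begins at an earlier source.
\end{proof}

A \emph{tiling} is a finite rooted tree of patches. Its root has label $\rho$, and each patch has one child for each of its holes, with the same label and region as that hole. The following lemma is proved in Section~\ref{sec:tiling}.

\begin{lemma}[Cheap Tilings]\label{lm:tiling}
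There is an absolute constant $C_0\ge1$ such that, for every $r$-tree $T^*$, some tiling has total length at most $C_0|T^*|$ and total penalty at most $\pi(V\setminus V(T^*))$.
\end{lemma}

\subsection{Fractional Tilings}

Fix a rational $\alpha>0$ and put $\cost(X)=2\alpha\len(X)+\pen(X)$. For weights $z_X\ge0$ on the patches, define
\[
 \supply_\lambda(f)=\sum_{X:\ \lambda(X)=\lambda,\ f\in\Gamma(X)}z_X,
 \qquad
 \demand_\lambda(f)=\sum_{X:\ f\text{ is in a hole of $X$ with label }\lambda}z_X,
\]
except that $\demand_\rho(f)=1$. Our linear program is
\begin{equation}\label{eq:lp}
 \min\Big\{\sum_X z_X\cost(X):\ z\ge0,\ \supply_\lambda(f)\ge\demand_\lambda(f)\text{ for all }\lambda,f\Big\}.
\end{equation}
Every tiling gives a feasible solution.

\begin{lemma}\label{lm:lp}
An optimal solution of~\eqref{eq:lp} with polynomial support can be found in polynomial time.
\end{lemma}
\begin{proof}
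The dual has polynomially many variables $\mu_\lambda(f)\ge0$. For each patch $X$ it has the constraint
\[
 \cost(X)+\sum_{\text{holes }(\lambda,\Gamma)\text{ of }X}\langle\mu_\lambda,\one_\Gamma\rangle-\langle\mu_{\lambda(X)},\one_{\Gamma(X)}\rangle\ge0 .
\]
By~\eqref{eq:region}, the left side is a term depending only on $\lambda(X)$ plus a sum over the steps of $X$. Buy contributes $2\alpha$ times the length of its path. Open contributes $-\langle\mu_\lambda,u_\lambda(B_\lambda)\rangle$. Fix contributes $2\alpha-\sigma\langle\mu_\lambda,u_\lambda(e)\rangle$. Leaf contributes its penalty.

For each start label, we minimize this sum by dynamic programming over pairs consisting of a state and a number of steps. This is an exact polynomial-time separation oracle. The ellipsoid method solves the dual using polynomially many constraints~\cite{GLS88}, and we solve the primal restricted to the corresponding patches.
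\end{proof}

\subsection{Rounding}

\begin{lemma}\label{lm:round}
Given a feasible solution $z$ of~\eqref{eq:lp}, we can find in polynomial time an $r$-tree $T$ with $\alpha|T|+\pi(V\setminus V(T))\le\sum_Xz_X\cost(X)$.
\end{lemma}
\begin{proof}
We consider only patches with $z_X>0$. For $f\in\Gamma(X)$, let $\chi_X(f)$ be $\alpha$ times the number of arcs of $S(X)$ on the boundary of $f$, plus the penalty of the leaf if $f$ is a leaf of $X$. An arc borders two triangles, so $\sum_{f\in\Gamma(X)}\chi_X(f)\le\cost(X)$.

We define values in order of decreasing depth. If $f$ is a leaf of $X$, let $\val_X(f)=\chi_X(f)$. If $f$ lies in a hole of $X$ with label $\lambda'$, let $\val_X(f)=\chi_X(f)+\val_{\lambda'}(f)$. Let $\val_\lambda(f)$ be the $z$-weighted average of $\val_X(f)$ over the patches with label $\lambda$ whose region contains $f$, or $0$ if there are none. Then, for each $f$,
\[
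 \sum_\lambda\supply_\lambda(f)\val_\lambda(f)
 =\sum_{X:\,f\in\Gamma(X)}z_X\chi_X(f)+\sum_{\lambda\ne\rho}\demand_\lambda(f)\val_\lambda(f).
\]
Values are non-negative and supply is at least demand. Cancelling the terms with $\lambda\neq\rho$ and summing over $f$ gives
\begin{equation}\label{eq:val}
 \sum_f\val_\rho(f)\le\sum_Xz_X\cost(X).
\end{equation}

We run $\textsc{Fill}(\rho,\cF)$, defined below, and return an $r$-tree spanning everything reachable by the selected arcs.

\begin{quote}
$\textsc{Fill}(\lambda,U)$: while $U\ne\varnothing$, do the following.
\begin{enumerate}
\item Choose a patch $X$ with label $\lambda$ such that $W=U\cap\Gamma(X)$ is non-empty and $\sum_{f\in W}\val_X(f)\le\sum_{f\in W}\val_\lambda(f)$.
\item Select every arc of $S(X)$ that borders a triangle of $W$.
\item For each hole $(\lambda',\Gamma')$ of $X$ meeting $W$, call $\textsc{Fill}(\lambda',W\cap\Gamma')$.
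\item Replace $U$ by $U\setminus W$.
\end{enumerate}
\end{quote}
In every call, each $f\in U$ has positive demand for $\lambda$, and hence positive supply. Moreover,
\[
 \sum_{X:\,\lambda(X)=\lambda}z_X\sum_{f\in U\cap\Gamma(X)}\big(\val_X(f)-\val_\lambda(f)\big)=0.
\]
So step~1 is always possible. The sets $W$ used at any one depth are disjoint, so there are polynomially many iterations.

\paragraph{Reachability.}
A vertex is \emph{reached} if it is reachable from $r$ by the arcs selected so far. It \emph{touches} a region if some incident triangle lies in the region, and is \emph{interior} if all of them do. We maintain the following invariant, which holds for $(\rho,\cF)$:
\begin{quote}
$(*)$ A vertex touching $U$ is reached if it is not interior to $U$ or if it lies on $P_\lambda$.
\end{quote}
We claim that after step~2:
\begin{itemize}
\item[(a)] every vertex that touches $W$ and is not interior to $W$ is reached;
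\item[(b)] every vertex of $V(X)$ that touches $W$ is reached.
\end{itemize}
For $\lambda=\rho$, claim (a) is vacuous. Otherwise we first show, by induction along $E_X$, that each vertex $p$ of $E_X$ touching $W$ is reached. By $(*)$ we may assume that $p\notin P_\lambda$ and that $p$ is interior to $U$. The arc of $E_X$ entering $p$ borders a triangle of $\Gamma(X)$. This triangle is incident with $p$, so it lies in $U$ and hence in $W$. The arc is therefore selected. Its tail touches $W$ and is reached by induction.

Now a vertex as in (a) is either not interior to $U$, or lies on the boundary $E_X\cup B_\lambda$ of $\Gamma(X)$. In each case it is reached.

For (b), use induction on the distance in $S(X)$ from $\{r\}\cup V(P_\lambda)$, which is finite by Lemma~\ref{lm:patch}. Distance zero is covered by $(*)$, and vertices not interior to $W$ are covered by (a). If a vertex is interior to $W$, all its entering arcs in $S(X)$ are selected and their tails touch $W$, so induction applies.

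Claim (a) preserves $(*)$ for $U\setminus W$. For a hole $(\lambda',\Gamma')$, both $P_{\lambda'}$ and the boundary of $\Gamma'$ lie in $V(X)$. So (a) and (b) give $(*)$ for $(\lambda',W\cap\Gamma')$.

\paragraph{Cost.}
Charge $\sum_{f\in W}\chi_X(f)$ to each iteration. This pays $\alpha$ for each selected arc. By Lemma~\ref{lm:patch}, every triangle $f$ is, in some iteration, a leaf of $X$ lying in $W$. By (b), the sources of that leaf incident with $f$ are reached. The penalties of all other vertices $t$ with $f(t)=f$ are included in $\chi_X(f)$.

So the total charge is at least $\alpha|T|+\pi(V\setminus V(T))$. By step~1 and induction on decreasing depth, $\textsc{Fill}(\lambda,U)$ and its recursive calls are charged at most $\sum_{f\in U}\val_\lambda(f)$. Now apply~\eqref{eq:val}.
\end{proof}

\subsection{General Costs}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
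On a unit instance, Lemmas~\ref{lm:tiling}--\ref{lm:round} give a tree $T$ such that, for every $T^*$,
\begin{equation}\label{eq:unit}
 \alpha|T|+\pi(V\setminus V(T))\le2C_0\alpha|T^*|+\pi(V\setminus V(T^*)).
\end{equation}
Put $C=16C_0$. For a general $n$-vertex instance, we generate polynomially many trees and return the one minimizing $c(T)/C+\pi(V\setminus V(T))$. One candidate spans all vertices reachable at cost zero. It suffices if $c(T^*)=0$.

Otherwise some $\Lambda\in\{2^ic(e):e\text{ an arc},\ 0\le i\le\lceil\log_2n\rceil\}$ satisfies $c(T^*)\le\Lambda\le2c(T^*)$, and we try all positive values in this set. Delete loops and arcs costing more than $\Lambda$. Replace each remaining arc $e$ by a directed path of $\lceil nc(e)/\Lambda\rceil+2$ arcs, whose new vertices have penalty zero. Delete the unreachable vertices, which $T^*$ also misses. Apart from trivial cases with fewer than four vertices, this is a unit instance in which $T^*$ has at most $4n$ arcs.

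Apply~\eqref{eq:unit} with $\alpha=\Lambda/(Cn)$. The first term on its right side is at most $\Lambda/2\le c(T^*)$. From the resulting tree $T$, keep the original arcs whose paths it uses completely. They form an $r$-tree with the same original vertices, of cost at most $(\Lambda/n)|T|=C\alpha|T|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give each terminal a penalty larger than the total cost of all arcs, and all other vertices penalty zero. On a feasible instance, the tree of Theorem~\ref{thm:pc} misses no terminal and costs at most $C\cdot\opt$.
\end{proof}

\section{Cheap Tilings}\label{sec:tiling}

We now prove Lemma~\ref{lm:tiling}. This is an existence proof, so the construction may depend on $T^*$. We show that detours can capture a constant fraction of any nearly shortest walk. We then find such walks near $T^*$ at every scale, and use them to cut up the sphere.

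\subsection{Braids}

A \emph{braid} $Y$ consists of a canonical path $P$ and some detours, each for a label with $P_\lambda=P$, whose cycles are pairwise vertex-disjoint. The side and depth of a label do not affect its set of detours, so we may choose them later.

\begin{lemma}\label{lm:braid}
Let $Q$ be a directed walk from $x$ to $v$ with $\ell\ge1$ arcs, where $d(x,v)\ge3\ell/4$. There is a braid on the canonical $x$--$v$ path $P$ that has at most $2\ell$ arcs and contains at least $\ell/8$ distinct arcs of $Q$.
\end{lemma}
\begin{proof}
Call $d(a,v)$ the \emph{height} of $a$, and put $m=d(x,v)$. Height drops by at most one along an arc, so $Q$ visits every height in $\{0,\dots,m\}$. At most $\ell-m$ of these heights are visited more than once. Call the unique visit to any of the others a \emph{pivot}. All earlier vertices of $Q$ are higher than a pivot, and all later vertices are lower.

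Pivots at consecutive heights are therefore joined by an arc of $Q$, which we call \emph{clean}. There are at least $m-2(\ell-m)\ge\ell/4$ clean arcs, all distinct.

Split $Q$ at every visit to $P$. Let $Z_1,Z_2,\dots$ be, in order, the resulting subwalks that contain a clean arc not on $P$. Such a subwalk has no inner vertex or arc on $P$. It runs from a vertex $y$ of $P$ to a lower, and hence later, vertex $y'$ of $P$. Take the label with base $P[y,y']$ in which $h^-$ and $h^+$ are the smallest and largest heights on $Z_i$.

Split $Z_i$ at its inner pivots. The inner vertices of each part have ranks strictly between those of its ends, so we can replace the part by a hop that is no longer. A clean arc is a part by itself and is its own hop. We obtain a detour $E_i$ that is no longer than $Z_i$ and contains all its clean arcs.

Both $E_i$ and its base stay in the height range of $Z_i$. The ranges of $Z_i$ and $Z_j$ are disjoint for $j\ge i+2$, because a clean arc of $Z_{i+1}$ separates them. Thus $P$ forms a braid with the odd-numbered detours, and another with the even-numbered ones. Both have at most $2\ell$ arcs, and one contains at least half of the clean arcs.
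\end{proof}

\begin{lemma}\label{lm:faces}
The boundary walk of each face of a braid consists of two directed paths of the braid, one traversed forwards and one backwards.
\end{lemma}
\begin{proof}
A braid with $m$ detours has $m+1$ faces. It is acyclic, so each boundary walk has a corner at which it switches from backwards to forwards. These are the corners between cyclically consecutive outgoing arcs, where a vertex of degree one has one corner. There is one such corner at the start of $P$, and one more for each detour. Hence each face has exactly one.
\end{proof}

\subsection{Simplifying the Tree at Every Scale}

Partition the arcs of $T^*$ into \emph{long paths}, by continuing the path entering each non-leaf vertex to a child with the deepest subtree. For each long path $Q$, define walks $Q_0=Q,Q_1,Q_2,\dots$ as follows.

Starting at its first vertex, divide $Q_j$ into \emph{level-$j$ pieces} of exactly $2^j$ arcs, followed by a shorter remainder. A piece is \emph{straight} if the distance from its start to its end is at least $\frac34 2^j$, and \emph{bent} otherwise. Obtain $Q_{j+1}$ by replacing every bent piece by the canonical path between its ends.

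Each replacement shortens the walk by at least $2^j/4$. Summing over all long paths,
\begin{equation}\label{eq:bent}
 \sum_j2^j\cdot\#\{\text{bent level-$j$ pieces}\}\le4|T^*|.
\end{equation}
Consequently the set $A^*$ of all arcs used by all these walks has $|A^*|\le|T^*|+\frac34\cdot4|T^*|=4|T^*|$.

For each straight piece, fix a braid as in Lemma~\ref{lm:braid}. Let $H_j$ be the union of $T^*$, all walks $Q_i$ with $i\le j$, and all braids of pieces of level at most $j$. The \emph{level-$j$ checkpoints} are $r$, the first vertices of the long paths with at least $2^j$ arcs, and the last vertices of the level-$j$ pieces.

\begin{lemma}\label{lm:check}
Every vertex of $H_j$ is reachable in $H_j$ from a level-$j$ checkpoint by a path of length at most $7\cdot2^j$.
\end{lemma}
\begin{proof}
We walk backwards. From a vertex of a braid, at most $2\cdot2^j$ arcs lead back to the start of its piece. From a vertex of $Q_i$, at most $2^i$ arcs lead back to the start of its piece or remainder, which lies on $Q_{i+1}$. Repeating this up to level $j$ takes at most $2\cdot2^j$ arcs. We arrive at the end of a level-$j$ piece or at the first vertex of $Q$.

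If this vertex is not a checkpoint, go up $T^*$ for $2^j$ arcs, stopping if we meet $r$. If we do not, the last arc traversed belongs to a long path with at least $2^j$ arcs. Repeating the argument on that path reaches a checkpoint within $2\cdot2^j$ more arcs.
\end{proof}

\subsection{Cutting the Sphere}

We grow a connected subgraph $K$ of $\Delta$, from the single vertex $r$ to all of $\Delta$. Each face $\Phi$ of $K$ is a region with one closed boundary walk, which we orient with $\Phi$ on its left. We assign a state to each face, and maintain unfinished patches whose unexpanded states are exactly these. Initially there is one face, with the start state of $\rho$.

Parts of $K$ serve only as dividing curves and are never bought. We keep track of a set of \emph{protected} vertices, which contains $V(T^*)$ and only shrinks, and a number $D$. The schedule in Section~\ref{sec:schedule} will guarantee:
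\begin{quote}
$(\dagger)$ Every protected vertex is reachable from $K$ by a directed path of length at most $D$ consisting of protected vertices.
\end{quote}
Taking the last vertex of $K$ on such a path shows the following. For each protected vertex $a$ inside or on the boundary of a face $\Phi$, some protected $b$ on the boundary of $\Phi$ has $d(b,a)\le D$.

\paragraph{The state of a face.}
A braid is added only when it is disjoint from $K$. We choose the side of each of its detours so that the detour's region does not touch $r$. A detour is traversed twice by boundary walks: along its \emph{inner side}, which faces its region, and along its \emph{outer side}. The outer side is \emph{pending} until we apply Open to it.

Each boundary walk is divided into \emph{segments} of three types, each traversed in either direction. The first two types carry \emph{licenses}, which are canonical paths.
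\begin{itemize}
\item A \emph{plain segment} is a canonical path or one edge of $\Delta$. It has at most two licenses, which together contain all its protected vertices.
\item A \emph{braided segment} is a directed path of a braid that uses detours only in full, and only along pending outer sides. Its license is the braid's path $P$.
\item A \emph{wire segment} is part of the inner side, or of the opened outer side, of a detour. Fixing a lift of the detour to $\cD_\lambda$, we regard it as a wire. Its sign is $+1$ on the inner side and $-1$ on the outer side.
\end{itemize}
In the state of $\Phi$, the set $L$ consists of the licenses of its segments, $O$ consists of its wire segments, and
\begin{equation}\label{eq:g}
 g=\one_\Phi+\sum_{E\text{ pending on }\partial\Phi}\one_{\Gamma_\lambda(E)}-\sum_{\text{wire segments }R}\sigma u_\lambda(R).
\end{equation}
Here each term uses its own label and sign, and $R$ is taken in its direction in $G$.

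We will keep the number of segments per face below $200$, and then this is a valid state. Indeed, by~\eqref{eq:green}, $\one_\Phi$ is a constant plus the sum of $w$ over the segments. Up to constants, the last sum in~\eqref{eq:g} cancels the wire segments. By~\eqref{eq:region}, the middle sum replaces each pending detour by its base, which turns each braided segment into a subpath of a canonical path. The remaining constant is $g(f_0)$, of absolute value $O(N)$.

We use five operations on a face $\Phi$. Each applies $O(1)$ rules, and none merges segments.

\paragraph{Marking a corner.}
This makes a given occurrence of a vertex on the boundary walk an end of a segment. If it lies inside a pending detour, first apply Open and make that detour a wire segment. By~\eqref{eq:region}, this adds $u_\lambda(B_\lambda)$ to~\eqref{eq:g}, as the rule requires. Then subdivide the segment at the corner, applying Cut if it is a wire. The other parts inherit their licenses.

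Marking adds at most $3$ segments. A marked protected vertex is a source, since it lies on a license or is the end of a wire. (While $K=\{r\}$ there is nothing to mark, and $r$ is always a source.)

\paragraph{Adding a spoke.}
A \emph{spoke} is a canonical path $R$ that starts on the boundary of $\Phi$ and otherwise lies inside $\Phi$, and whose protected vertices are within distance $D$ of its start. To add it to $K$, mark its starting corner. If $R$ has protected vertices, let $a$ and $a'$ be the first and last. By $(\dagger)$, we can mark a protected boundary vertex $b$ with $d(b,a)\le D$. Buy the canonical $b$--$a$ path, and then $R[a,a']$.

The two sides of $R$ become plain segments, with license $R[a,a']$ if it was bought. The $b$--$a$ path is discarded from $L$ and is not added to $K$, so it need not stay in $\Phi$. The function $g$ does not change. The operation adds at most $8$ segments and buys length at most $2D$.

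\paragraph{Adding an edge.}
Let $e$ be an edge of $\Delta$ inside $\Phi$ with both ends in $K$. Mark its two corners, and buy the one-vertex paths at its protected ends as licenses. Since $K$ is connected, $e$ divides $\Phi$ into two faces, and it is a plain segment of each. Formula~\eqref{eq:g} is additive, so this is a Split. It adds at most $8$ segments in total and buys length zero.

\paragraph{Adding a chord.}
This is the fundamental-cycle separator~\cite{LT79} applied to $\Phi$. Take the shortest-path forest from $V(K)$ to the vertices inside $\Phi$, with our tie-breaking. Its paths are canonical and lie in $\Phi$. By $(\dagger)$, its protected vertices have depth at most $D$. The remaining edges inside $\Phi$ are dual to a spanning tree on the triangles of $\Phi$, of maximum degree $3$.

Choose one such edge $e$. Add the missing parts of the forest paths to its two ends, as at most two spokes, and then add $e$. The two new faces are the components of the dual tree without $e$. This \emph{chord} adds at most $24$ segments and buys length at most $4D$. It exists whenever $\Phi$ has at least two triangles.

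If $\Phi$ has $m>3$ segments, assign each to the triangle on the left of its first edge. A triangle receives at most three. At a weighted centroid of the dual tree, the heaviest branch has weight between $(m-3)/3$ and $m/2$. Cutting off this branch gives a \emph{balanced chord}, after which both faces have at most $2m/3+25$ segments.

\paragraph{Adding a braid.}
Let $Y$ be a braid inside $\Phi$, disjoint from $K$, all of whose vertices are protected. Using $(\dagger)$, mark a protected boundary vertex, buy a path of length at most $D$ from it to the start of $P$, and buy $P$. Add a shortest path from $V(K)$ to $V(Y)$ as a spoke. It meets $Y$ only at its tip. Now add $Y$ to $K$.

The regions of the detours of $Y$ are pairwise nested or disjoint. The face $\Phi$ loses the maximal ones, and their detours become pending on its boundary, so $g$ does not change. By Lemma~\ref{lm:faces}, the face of $Y$ containing the spoke is bounded by two braided segments. We mark the corner at the tip of the spoke and splice this walk into the old boundary there. In all, this face gains at most $3+8+2+3=16$ segments.

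Every other face of $Y$ lies immediately inside the cycle of exactly one detour $E$. By Lemma~\ref{lm:faces}, its boundary consists of the inner side of $E$ and at most three braided segments. This face and the regions pending on it partition $\Gamma_\lambda(E)$. By~\eqref{eq:region} and~\eqref{eq:g}, its state is the start state of $\lambda$, and we begin a new patch there. Its depth is one more than that of the patch holding the outer side of $E$.

The operation buys length at most $3D+|P|$. Each arc of each detour will later be fixed twice, once on each side.

\subsection{The Schedule}\label{sec:schedule}

\begin{proof}[Proof of Lemma~\ref{lm:tiling}]
The construction is a sequence of \emph{events}, each adding a spoke, a braid or a chord. After each event, we add a balanced chord to each face with more than $150$ segments. There are at most two such faces, and each has at most $174$ segments. The resulting faces have at most $141$. So faces have at most $150$ segments between events, and fewer than $200$ at all times.

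\paragraph{The stages.}
Choose $J\ge0$ with $2^{J+1}>|T^*|$. We run stages $j=J,J-1,\dots,0$. In stage $j$ the protected set is $V(H_{j+1})$, and $D=18\cdot2^j$. While some level-$j$ checkpoint $v$ has distance more than $2\cdot2^j$ from $V(K)$ in $H_j$, we perform one of two events.
\begin{enumerate}
\item If $v$ is the end of a straight level-$j$ piece, add the braid $Y$ of that piece. Every vertex of $Y$ reaches $v$ within $Y\subseteq H_j$ in at most $2\cdot2^j$ steps. Hence $Y$ is disjoint from $K$, as required.
\item Otherwise, add a shortest path from $V(K)$ to $v$ as a spoke.
\end{enumerate}
In both cases $v$ joins $K$, so the stage ends.

We verify $(\dagger)$. The only level-$(J+1)$ checkpoint is $r$, so Lemma~\ref{lm:check} gives $(\dagger)$ for stage $J$. After stage $j$, the same lemma puts every vertex of $H_j$ within distance $9\cdot2^j=18\cdot2^{j-1}$ of $K$ in $H_j$. This is $(\dagger)$ for stage $j-1$. Enlarging $K$ preserves $(\dagger)$.

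At the end of stage $0$, still with $D=18$, we add a spoke to each vertex of $T^*$ that is not yet in $K$.

\paragraph{Finishing the patches.}
Now $V(T^*)\subseteq V(K)$. Reduce the protected set to $V(T^*)$, so that $(\dagger)$ holds with $D=0$. Add chords, at no cost, until all faces are triangles.

In each triangle $f$, open any pending detour, mark the three corners, buy the one-vertex paths at the protected corners, and fix the wires, which are now single arcs. By~\eqref{eq:g}, we then have $g=\one_{\{f\}}$, and we apply Leaf. Each triangle is a leaf exactly once, and its corners in $T^*$ are sources. The total penalty is therefore at most $\pi(V\setminus V(T^*))$.

The whole outer side of a detour stays in one patch, where it is opened once and fixed arc by arc. The inner side is fixed in the patch begun for that detour. So each hole has a child patch with the same label and region. Each event adds an edge to $K$, so we use $O(N)$ rules in total, with a constant independent of $M$. There are at most $|\cF|<2N$ patches, which bounds the depths. For large enough $M$, we have constructed a tiling.

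\paragraph{The length.}
An event in stage $j$ contributes length $O(2^j)$, including its balanced chords and the later Fix steps for its detours. It remains to sum $2^j$ over these events.

A braid is disjoint from $K$ when it is added, so by Lemma~\ref{lm:braid} it brings at least $2^j/8$ new arcs of $A^*$ into $K$. Braid events therefore contribute at most $8|A^*|\le32|T^*|$.

An event of the second kind is caused by a bent level-$j$ piece, or by a long path with at least $2^j$ arcs. Each causes at most one event in stage $j$. By~\eqref{eq:bent} and a geometric sum, these contribute at most $4|T^*|+2|T^*|$.

Finally, at most $|T^*|$ spokes are added at the end of stage $0$. The sum is at most $39|T^*|$, so the tiling has length $O(|T^*|)$.
\end{proof}

\section{Application to Directed $k$-MST}

We use the Lagrangian method developed for undirected $k$-MST by Garg~\cite{Garg96} and by Chudak, Roughgarden and Williamson~\cite{CRW04}.

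\begin{proof}[Proof of Theorem~\ref{thm:kmst}]
Assume the instance is feasible. We can test whether $\opt=0$, so assume that $\opt$ is at least the smallest positive arc cost $c_{\min}$. Guess the largest distance from $r$ to a vertex of an optimal tree, and delete all vertices farther away. Every remaining vertex is reachable at cost at most $\opt$.

Let $\tau(T)$ be the number of terminals in $T$. With penalty $\theta$ on each terminal, Theorem~\ref{thm:pc} gives a tree satisfying
\begin{equation}\label{eq:lag}
 c(T)/C\le\opt+\theta\,(\tau(T)-k).
\end{equation}
For $\theta=0$, the tree $\{r\}$ satisfies~\eqref{eq:lag} and has fewer than $k$ terminals. For $\theta$ above the total arc cost, \eqref{eq:lag} forces $\tau(T)\ge k$. Binary search finds $\theta_1<\theta_2\le\theta_1+c_{\min}/n$ and corresponding trees with $\tau(T_1)<k\le\tau(T_2)$.

Put $q=k-\tau(T_1)$ and $\beta=q/(\tau(T_2)-\tau(T_1))$. By~\eqref{eq:lag}, $c(T_1)\le C\cdot\opt$. Adding the two instances of~\eqref{eq:lag} with weights $1-\beta$ and $\beta$ gives $\beta c(T_2)\le2C\cdot\opt$.

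Color the terminals of $T_2$ outside $T_1$; there are at least $q/\beta$. While at least $q$ colored vertices remain, take a deepest vertex whose subtree has at least $q$ of them. Starting from this vertex, add its child subtrees one at a time until between $q$ and $2q$ colored vertices are included. Remove the arcs of this subtree and uncolor its vertices.

This produces $m\ge1$ arc-disjoint out-trees with $2qm+q>q/\beta$, so $m\ge1/(3\beta)$. The cheapest costs at most $3\beta c(T_2)\le6C\cdot\opt$. Together with $T_1$ and a shortest path from $r$ to its root, it reaches at least $k$ terminals at cost at most $(7C+1)\opt$.
\end{proof}

\begin{thebibliography}{CJKZZ24}
\small

\bibitem[BKM09]{BKM09} G.~Borradaile, P.~Klein, and C.~Mathieu. An $O(n\log n)$ approximation scheme for Steiner tree in planar graphs. \emph{ACM Trans. Algorithms}, 2009.

\bibitem[CCC+99]{CCC99} M.~Charikar, C.~Chekuri, T.~Cheung, Z.~Dai, A.~Goel, S.~Guha, and M.~Li. Approximation algorithms for directed Steiner problems. \emph{J. Algorithms}, 1999.

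\bibitem[CHX24]{CHX24} T.~M.~Chan, Q.~He, and J.~Xue. Enclosing points with geometric objects. arXiv:2402.17322, 2024.

\bibitem[CJ25]{CJ25} C.~Chekuri and R.~Jain. A polylogarithmic approximation for directed Steiner forest in planar digraphs. \emph{SODA}, 2025. arXiv:2410.17403.

\bibitem[CJ26]{CJ26} C.~Chekuri and R.~Jain. Length-constrained network design in planar digraphs. arXiv:2607.25811, 2026.

\bibitem[CJKZZ24]{CJKZZ24} C.~Chekuri, R.~Jain, S.~Kulkarni, D.~W.~Zheng, and W.~Zhu. From directed Steiner tree to directed polymatroid Steiner tree in planar graphs. \emph{ESA}, 2024. arXiv:2407.01904.

\bibitem[CRW04]{CRW04} F.~Chudak, T.~Roughgarden, and D.~Williamson. Approximate $k$-MSTs and $k$-Steiner trees via the primal-dual method and Lagrangean relaxation. \emph{Math. Programming}, 2004.

\bibitem[DHK14]{DHK14} E.~Demaine, M.~Hajiaghayi, and P.~Klein. Node-weighted Steiner tree and group Steiner tree in planar graphs. \emph{ACM Trans. Algorithms}, 2014.

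\bibitem[EMV87]{EMV87} R.~Erickson, C.~Monma, and A.~Veinott. Send-and-split method for minimum-concave-cost network flows. \emph{Math. Oper. Res.}, 1987.

\bibitem[FM23a]{FM23a} Z.~Friggstad and R.~Mousavi. A constant-factor approximation for quasi-bipartite directed Steiner tree on minor-free graphs. \emph{APPROX}, 2023.

\bibitem[FM23b]{FM23b} Z.~Friggstad and R.~Mousavi. An $O(\log k)$-approximation for directed Steiner tree in planar graphs. \emph{ICALP}, 2023. arXiv:2302.04747.

\bibitem[Gar96]{Garg96} N.~Garg. A 3-approximation for the minimum tree spanning $k$ vertices. \emph{FOCS}, 1996.

\bibitem[GLS88]{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem[HK03]{HK03} E.~Halperin and R.~Krauthgamer. Polylogarithmic inapproximability. \emph{STOC}, 2003.

\bibitem[KT02]{KT02} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM}, 2002.

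\bibitem[Le26]{Le26} H.~Le. Planar graphs embed into graphs with treewidth $O(\log n/\epsilon)$. arXiv:2611.31072, 2026.

\bibitem[LT79]{LT79} R.~Lipton and R.~Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 1979.

\bibitem[PP93]{PP93} J.~Park and C.~Phillips. Finding minimum-quotient cuts in planar graphs. \emph{STOC}, 1993.

\bibitem[Tho04]{Tho04} M.~Thorup. Compact oracles for reachability and approximate distances in planar digraphs. \emph{J. ACM}, 2004.

\end{thebibliography}
\end{document}
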